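# Gradient blow-up for the viscous Hamilton–Jacobi equation in any dimension: hidden regularity and the generic singularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $u_t-\Delta u=|\nabla u|^p+h(x)$, $p>2$, with zero Dirichlet data in a smooth bounded domain. We prove that, although the normal derivative $u_\nu$ blows up, the function $u_\nu^{2-p}$ stays of class $C^{2+\alpha,1+\alpha/2}$ near the singular set, up to the blow-up time. No symmetry, convexity or monotonicity is assumed. We deduce that for an open and dense set of blowing-up data the singularity is a single point, the rate is exactly $(T-t)^{-1/(p-2)}$, and the space-time profile is explicit. We also settle two open problems for $p>3$, posed by Attouchi–Souplet and Porretta–Souplet.

## 1. Introduction

Bounded solutions of semilinear heat equations with superquadratic gradient terms can have singular gradients. Fila and Lankeit [FL] constructed radial solutions of $u_t=\Delta u+uu_r^3$ whose singularity copies that of a stationary solution, with the deviation controlled by a linear equation of Bessel type. Their singularity is present in the initial data. The basic question of the subject is what such singularities look like when they *form* from general smooth data. We answer it, for generic data, for the model problem

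$$u_t-\Delta u=|\nabla u|^p+h(x)\ \text{ in }\Omega\times(0,T),\qquad u=0\ \text{ on }\partial\Omega,\qquad u(\cdot,0)=u_0. \tag{1.1}$$

Throughout, $p>2$, $n\ge2$, $\Omega\subset\mathbb R^n$ is a bounded $C^\infty$ domain, $h\in C^\infty(\overline\Omega)$, and
$$u_0\in\mathcal X=\{\varphi\in C^1(\overline\Omega):\varphi|_{\partial\Omega}=0\}.$$
Let $T=T(u_0)$ be the classical existence time. If $T<\infty$, then $u$ stays bounded and $\|\nabla u(t)\|_\infty\to\infty$. The set $S$ of points near which $\nabla u$ is unbounded lies in $\partial\Omega$ [SZ].

### Previous results

* **Rate.** Every blow-up solution satisfies $\|\nabla u(t)\|_\infty\ge c(T-t)^{-1/(p-2)}$ [CG, GH, PS3]. Mizoguchi and Souplet [MS] classified the rates in one dimension and in the radial case; they are $(T-t)^{-k/(p-2)}$, $k\in\mathbb N$. For nonradial solutions, upper bounds were known only for time-increasing solutions. Attouchi and Souplet [AS] proved the sharp bound for $p<3$ in convex domains and for $p\le3$ in balls and annuli, and an almost sharp bound for $p\le3$ in general domains. They left $p>3$ open [AS, Remark 1.3(a)].
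* **Profile.** Filippucci, Pucci and Souplet [FPS] found the profile in the normal direction for all solutions. See [CS] and [N] for recent Liouville theorems and elliptic boundary asymptotics. The tangential behaviour $u_\nu\asymp|\xi|^{-2/(p-2)}$ was proved by Porretta and Souplet [PS1] for $n=2$, $p\le3$, a flat boundary and tangentially monotone solutions. They left $p>3$ open [PS1, §1.3(d)].
* **Blow-up set.** Single-point blow-up was known for special symmetric data in planar domains [LS, E].

### New results

Near $\partial\Omega$ write $x=\xi+y\nu(\xi)$, where $\xi\in\partial\Omega$ and $\nu$ is the inner normal. Let $D$ denote derivatives in $\xi$ at fixed $y$. Near a given boundary point, $\xi$ also denotes geodesic normal coordinates centred there.

Fix a smooth decreasing $\Phi:\mathbb R\to(0,\infty)$ with $\Phi(\sigma)=\sigma^{2-p}/(p-2)$ for $\sigma\ge1$, and put
$$m=\Phi(u_\nu)\quad\text{on }\partial\Omega\times(0,T).$$

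**Theorem A (hidden regularity).** *There is $\alpha=\alpha(p)\in(0,1)$ with the following property. If $\|u_0\|_{C^1}\le K$ and $\tau>0$, then $m$, $m_t$, $Dm$ and $D^2m$ are bounded and $\alpha$-Hölder continuous, for the parabolic distance, on $\partial\Omega\times[\tau,T)$. The bounds depend only on $\Omega,p,h,K,\tau$.*

If $T<\infty$, these functions therefore extend to $t=T$. For $a\in S$ set
$$\lambda(a)=-m_t(a,T),\qquad q_a(\xi)=\tfrac12D^2m(a,T)[\xi,\xi],\qquad \lambda_*=\min_S\lambda .$$

**Theorem B (all singularities).** *Let $T<\infty$. Then $S=\{m(\cdot,T)=0\}$. Each $a\in S$ satisfies $\lambda(a)\ge0$, $q_a\ge0$, and the following.*

(i) *As $(x,t)\to(a,T)$,*
$$m(\xi,t)=\lambda(a)(T-t)+q_a(\xi)+O\big((|\xi|^2+T-t)^{1+\alpha/2}\big),$$
$$\nabla u=\Big[\big((p-2)m(\xi,t)\big)^{\frac{p-1}{p-2}}+(p-1)y\Big]^{-\frac1{p-1}}\big(\nu(a)+o(1)\big).$$

(ii) *We have $\lambda(a)=\lim_{y\to0}u_t(a+y\nu(a),T)$, and*
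$$\lim_{t\to T}(T-t)^{\frac1{p-2}}\|\nabla u(t)\|_\infty=\big((p-2)\lambda_*\big)^{-\frac1{p-2}}\in(0,\infty].$$

(iii) *If $u_t\ge0$ near $(a,T)$, then $\lambda(a)>0$.*

(iv) *Suppose that $h=0$, that $\partial\Omega$ is flat near $a$, that $a$ is isolated in $S$, and that $\xi_1u_{\xi_1}\le0$ near $(a,T)$. Then $q_a(e_1)>0$.*

(v) *Let $\bar u$ be a continuation of $u$ beyond $T$ which is continuous on $\overline\Omega$, solves the equation classically in $\Omega$, and is nonnegative on $\partial\Omega$. Then $\bar u(a,T+\sigma)\ge\lambda(a)\sigma-o(\sigma)$ as $\sigma\downarrow0$.*

For solutions of (1.1), parts (ii) and (iii) solve the problem of [AS], for all $p>2$ and all smooth domains. Parts (i) and (iv) solve the problem of [PS1]. In both cases we obtain exact asymptotics.

When $h=0$ and $u_0\ge0$, part (v) applies to the global viscosity solution [BD, PS2]. If $\lambda(a)>0$, that solution loses its boundary condition immediately after $T$.

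Let $\mathcal G$ be the set of $u_0\in\mathcal X$ such that $T<\infty$, $S$ is a single point $a$, $\lambda(a)>0$, and $q_a$ is positive definite. For these data,
$$u_\nu(\xi,t)\sim\big[(p-2)\big(\lambda(a)(T-t)+q_a(\xi)\big)\big]^{-1/(p-2)}\qquad\text{as }(\xi,t)\to(a,T).$$

**Theorem C (the generic singularity).**

(i) *$\mathcal G$ is open in $\mathcal X$ and dense in $\{u_0\in\mathcal X:T(u_0)<\infty\}$. On $\mathcal G$, the quantities $T,a,\lambda(a),q_a$ depend continuously on $u_0$.*

(ii) *Let $u_0,\varphi\in\mathcal X$ with $0\le\varphi\not\equiv0$. For almost every $\sigma$ with $T(u_0+\sigma\varphi)<\infty$, the solution with data $u_0+\sigma\varphi$ has $\lambda_*>0$.*

Exceptional data exist in every domain. For $h=0$, the threshold solution on a ray of nonnegative data blows up [PS2], and it is a limit of global solutions. It therefore has $\lambda_*=0$, by §7.1. We do not classify these faster singularities.

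**Method.** We start from the Liouville theorem and the rescaling idea of [FPS]. Convexity of $|\cdot|^p$ gives a one-sided bound on $D^2u$, as observed in the flat case in [PS1], and we upgrade it to a nearly sharp two-sided bound. It follows that, outside a thin layer, $u$ equals the singular stationary profile minus $m$. The difference from that profile nearly solves a Bessel heat equation, as in [FL, MS]. The boundary is a removable set for this equation, so the thin layer has little effect and $m$ is regular. Genericity comes from a penalized minimization of the blow-up time.

## 2. The natural scale

Set
$$\beta=\frac1{p-1},\qquad\mu=\frac{1-\beta}2,\qquad s=\frac\beta2,\qquad\kappa=\frac{s\mu}{12},\qquad U(y)=\frac{\beta^\beta}{1-\beta}\,y^{1-\beta}.$$
Then $U'=(\beta/y)^\beta$ and $U''=-(U')^p$. The linearized operator is
$$Lz=z_t-\Delta z-b\cdot\nabla z,\qquad b=p|\nabla u|^{p-2}\nabla u .$$

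In §§2–5 constants depend only on $\Omega,p,h,K$. The letter $\varepsilon$ denotes an arbitrarily small positive number. It may change from line to line, and constants and smallness thresholds may depend on it.

We use standard parabolic estimates and the standard local theory [QS]. In particular, $T$ is lower semicontinuous on $\mathcal X$, and $u$ depends continuously on $u_0$, in $C^1$, before time $T$. There is $t_1=t_1(K)>0$ such that $T>3t_1$ and $|\nabla u|\le C$ for $t\le3t_1$. For $t\ge t_1$, with $\delta=\operatorname{dist}(\cdot,\partial\Omega)$,
$$|u_t|\le C,\qquad|\nabla u|\le C\delta^{-\beta},\qquad|u|\le C\delta^{1-\beta}. \tag{2.1}$$

These bounds are known [SZ], and we recall the proof. The first follows from $Lu_t=0$. Hence $w=|\nabla u|^2$ satisfies
$$Lw=-2|\nabla^2u|^2+2\nabla h\cdot\nabla u\le-cw^p+C.$$
Let $\tilde\delta\asymp\delta$ be smooth. At a maximum of $\tilde\delta^{2\beta}w$ with $t>t_1$ we get $w^p\le C(1+w\delta^{-2}+w^{(p+1)/2}\delta^{-1})$. This gives the second bound, and integration gives the third.

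**Liouville theorem** [FPS, Theorem 1.1]. *If $v\in C^2(\mathbb R^n_+)\cap C(\overline{\mathbb R^n_+})$ solves $-\Delta v=|\nabla v|^p$ and vanishes on $\{x_n=0\}$, then $v=0$ or $v=U(x_n+l)-U(l)$ for some $l\ge0$.*

For $t\ge2t_1$, let $\mathfrak r(x,t)$ be the largest $r\le\sqrt{t_1}$ such that $|\nabla u|\le r^{-\beta}$ on the cylinder $(B_r(x)\cap\overline\Omega)\times(t-r^2,t]$. By (2.1), $\mathfrak r\ge c\delta$.

**Lemma 1.** *Consider solutions $u^j$ with $\|u^j_0\|_{C^1}\le K$, and points with $r_j=\mathfrak r(x_j,t_j)\to0$. Rotate so that $\nu(\xi_j)=e_n$. Along a subsequence,*
$$v_j(x,t)=r_j^{\beta-1}u^j(\xi_j+r_jx,\,t_j+r_j^2t)$$
*converges to some $U(x_n+l)-U(l)$. The convergence is in $C^\infty$, up to the boundary, on the backward cylinder of radius $1/2$ about the image of $(x_j,t_j)$.*

*Proof.* The functions $v_j$ satisfy the last two bounds in (2.1). Their time derivatives and source terms are $O(r_j^{1+\beta})$. So a subsequence converges locally uniformly to a function $v$ as in the Liouville theorem.

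Suppose $v=0$. On the unit backward cylinder at a boundary point $(x^*,t^*)$ of the rescaled domain, put
$$\phi=|x-x^*|^2+t^*-t+(2n+2)(2\delta-\delta^2).$$
For large $j$ we have $\phi_t-\Delta\phi\ge1$. Thus, for each small $\theta>0$ and large $j$, comparison gives $|v_j|\le\theta\phi$. It follows that $|v_j|=o(1)\,\delta$ on bounded sets.

Now $v_j$ solves a linear equation with drift at most $C/\delta$. Interior gradient estimates therefore give $\nabla v_j\to0$ uniformly on bounded sets. This contradicts the maximality of $r_j$.

So $v\neq0$. On the unit cylinder about the image of $(x_j,t_j)$ we have $|\nabla v_j|\le1$, which gives $C^{2,1}$ convergence on smaller cylinders. Since $\nabla v\ne0$, the nonlinearity is smooth there, and we can bootstrap. ∎

Fix a collar $\{y<y_0\}$. Where $u_y>0$, define
$$\rho=\beta u_y^{1-p},\qquad\ell=\rho|_{y=0}.$$
For a small constant $\rho_0$, let $\Sigma=\{y<y_0,\ u_y>0,\ \rho<\rho_0\}$. In $\Sigma$,
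$$u_y=U'(\rho),\qquad m=U(\ell)\asymp\ell^{2\mu}.$$
We write $f=\mathcal O(\rho^\gamma)$ if $|\nabla^i\partial_t^jf|\le C_{ij}\rho^{\gamma-i-2j}$ for all $i,j\ge0$.

Since $\mathfrak r\le\rho/\beta$, Lemma 1 and an argument by contradiction give, uniformly as $\rho\to0$,
$$\begin{gathered}\rho\asymp\mathfrak r,\qquad u=\mathcal O(\rho^{1-\beta}),\qquad|Du|=o(u_y),\qquad\rho_y=1+o(1),\\ L(\rho^{-\gamma})=\big(\gamma(\beta-\gamma)+o(1)\big)\rho^{-\gamma-2}.\end{gathered}\tag{2.2}$$
Indeed, in the limit $\rho=x_n+l$ and $b=(1+\beta)e_n/\rho$.

Take $\rho_0$ so small that $\frac12\le\rho_y\le2$ in $\Sigma$. Then $\Sigma$ contains the normal segment below each of its points, and $\rho\asymp\ell+y$. Lemma 1 also shows that $\mathfrak r\ge c(\rho_0)$ outside $\Sigma$. There, Schauder theory bounds $u$ in $C^{3+\theta,(3+\theta)/2}$ for every $\theta<1$, on cylinders of fixed size.

We use two consequences of (2.2) repeatedly.

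**(S)** If $z=0$ on $\{y=0\}$, $|z|\le C\rho^\gamma$ and $Lz=\mathcal O(\rho^{\gamma-2})$, then $z=\mathcal O(\rho^\gamma)$. This is the Schauder estimate on backward cylinders of radius $c\rho$.

**(M)** Let $0<\gamma<\beta$, and consider a region where $\rho$ is small, depending on $\gamma$. If $Lz\le A\rho^{-2-\gamma}$ in the region and $z\le A\rho^{-\gamma}$ on its parabolic boundary, then $z\le C_\gamma A\rho^{-\gamma}$. This is the maximum principle, applied for $t\le t'<T$, where everything is smooth.

## 3. Tangential estimates

**Lemma 2.** *In $\Sigma$,*
$$u_t=\mathcal O(1),\qquad Du=\mathcal O(\rho^{\mu-\varepsilon}),\qquad D^2u=\mathcal O(\rho^{-\varepsilon}).$$

*Proof.* The first claim follows from (2.1) and (S).

In the coordinates $(\xi,y)$, the Laplacian has smooth coefficients and $|\nabla u|^p=H(x,\partial u)$, with $H$ convex and $p$-homogeneous in its second argument. Write $H',H'',\dots$ for derivatives in that argument. Evaluated at $\partial u$, the function $H^{(j)}$ and its $x$-derivatives are $\mathcal O(\rho^{-1-\beta+j\beta})$. In particular $H''=\mathcal O(\rho^{-2\mu})$.

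Let $Y$ be a smooth vector field on $\partial\Omega$, extended independently of $y$, with flow $\phi_\sigma$. Then $u\circ\phi_\sigma$ solves the equation for the pulled-back metric and source. We differentiate this equation in $\sigma$. The functions $Yu$ and $Y^2u$ vanish on $\{y=0\}$, and they are bounded where $\rho$ is bounded below.

One differentiation gives
$$L(Yu)=\mathcal O(\rho^{-1-\beta})=\mathcal O(\rho^{2\mu-2}). \tag{3.1}$$
By (M) and (S), $Yu=\mathcal O(\rho^{-\varepsilon})$. A second differentiation then gives
$$L(Y^2u)=H''[\partial Yu,\partial Yu]+\mathcal O(\rho^{-2-\varepsilon}). \tag{3.2}$$
The remainder collects the terms in which a $\sigma$-derivative falls on a coefficient. These have size $|\partial^2Yu|$, $\rho^{-1}|\partial Yu|$ or $\rho^{-1-\beta}$.

Since $H''\ge0$, (M) yields $Y^2u\ge-C\rho^{-\varepsilon}$. Hence $Y^2u\ge-Cy^{-\varepsilon}$ in the whole collar.

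If $f:\mathbb R\to\mathbb R$ satisfies $f''\ge-A$, then $f'(0)^2\le2A\operatorname{osc}f$. Apply this to $f(\sigma)=u(\phi_\sigma(\xi),y,t)$, whose oscillation is at most $Cy^{2\mu}$ by (2.1). We obtain $|Yu|\le Cy^{\mu-\varepsilon}$. By (3.1) and (S), $Yu=\mathcal O(\rho^{\mu-\varepsilon})$.

The whole right side of (3.2) is now $\mathcal O(\rho^{-2-\varepsilon})$. So (M) and (S) give $Y^2u=\mathcal O(\rho^{-\varepsilon})$. Polarization in $Y$ finishes the proof. ∎

Lemma 2 gives
$$|D\rho|\le C\rho^{1-\mu-\varepsilon},\qquad|\rho_t|\le C\rho^{\beta},\qquad|Dm|\le Cm^{\frac12-\varepsilon},\qquad|m_t|\le C. \tag{3.3}$$

For $P_0=(\xi_0,t_0)$, use normal coordinates at $\xi_0$ and set
$$Q_R'=\{|\xi|<R,\ t_0-R^2<t\le t_0\},\qquad Q_R=Q_R'\times\{0\le y<R\}.$$
A *cutoff* for $Q_R$ is a smooth function, at scale $R$, which equals $1$ on $Q_{R/2}$ and vanishes near $\{|\xi|=R\}$, $\{y=R\}$ and $\{t=t_0-R^2\}$. We always assume $R\le R_0$, a small constant.

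Since $\mu<\frac12$ and $2/(1-\beta)>2+2\beta$, (3.3) implies three facts.

**(G1)** At fixed $y$, a small value of $\rho$ changes by at most a factor $2$ within parabolic distance $\rho^{1/2}$.

**(G2)** If $\ell(P_0)\le R$, then $Q_{2R}\subset\Sigma$ and $\rho\le CR$ there.

**(G3)** If $m(P_0)\le R^2$, then $m\le CR^{2-\varepsilon}$ and $\ell\le R^{2+2\beta}$ on $Q'_{2R}$.

**Lemma 3.** *Where $m$ is small, $|D^3m|\le Cm^{-1/2-\varepsilon}$.*

*Proof.* Differentiate the equation three times in $\xi$. By Lemma 2, the terms $H''[\partial Du,\partial D^2u]$ and $H'''[\partial Du,\partial Du,\partial Du]$ are $\mathcal O(\rho^{-2-\mu-\varepsilon})$. All terms with a differentiated coefficient are $\mathcal O(\rho^{-2-\varepsilon})$. Thus $L(D^3u)=\mathcal O(\rho^{-2-\mu-\varepsilon})$.

Take $R=m(P_0)^{1/2+\varepsilon}$, so that $\ell(P_0)\ll R$. By (3.3), $m\asymp m(P_0)$ on $Q_R'$. Hence $\rho^{-\mu}\le Cm^{-1/2}\le C/R$ in $Q_R$.

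Let $\chi$ be a cutoff for $Q_R$. Since $D^3u=\mathcal O(\rho^{-1-\varepsilon})$ and $|L\chi|\le C/(R\rho)$, we have
$$|L(\chi D^3u)|\le CR^{-1}\rho^{-2-\varepsilon}.$$
By (M) and (S), $|D^3u_y|\le CR^{-1}\ell^{-1-\varepsilon}$ at $P_0$. The chain rule now gives
$$|D^3m|\le C\big(\ell|D^3u_y|+\ell^{1+\beta}|Du_y||D^2u_y|+\ell^{1+2\beta}|Du_y|^3\big)\le C\ell^{-\varepsilon}(R^{-1}+\ell^{-\mu}).\qquad∎$$

Write $\Delta=\partial_y^2+k\partial_y+\Delta'$, where $\Delta'$ involves only $D$ and $D^2$. Let $k_0=k(\xi,0)$, and define the singular profile with its curvature correction:
$$V(\xi,y)=\int_0^yU'(\eta)\Big(1-\frac{k_0\eta}2\Big)\,d\eta .$$
The function $y^{1+\beta}(\Delta V+|\nabla V|^p)$ is smooth up to $y=0$. Its terms of order $0$ and $1$ in $y$ vanish, because $U''=-(U')^p$ and $(p-1)y(U')^{p-1}=1$. Hence
$$\Delta V+|\nabla V|^p=y^{2\mu}\cdot(\text{a smooth function}). \tag{3.4}$$

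**Lemma 4.** *In $\Sigma$ we have $\rho_y=1+O(\rho)$ and*
$$|u-V+m|\le C(\ell y^{-\beta}+y^{2-\varepsilon}). \tag{3.5}$$
*In the whole collar,*
$$u\le V+Cy^{2-\varepsilon}. \tag{3.6}$$

*Proof.* By Lemma 2, $|\nabla u|^p-u_y^p=O(\rho^{-2\mu}|Du|^2)=O(\rho^{-\varepsilon})$. So the equation reads $u_{yy}+ku_y+u_y^p=O(\rho^{-\varepsilon})$. Equivalently,
$$\rho_y=-u_y^{-p}u_{yy}=1+\frac{k_0}\beta\rho+O(\rho^{1+\beta-\varepsilon}).$$
Integration gives first $\rho=\ell+y+O(y\rho)$, and then
$$\rho=\ell+y+\frac{k_0}\beta\Big(\ell y+\frac{y^2}2\Big)+O(y\rho^{1+\beta-\varepsilon}).$$
Expand $u_y=U'(\rho)$ at $\ell+y$, and use
$$U''(\ell+y)\Big(\ell y+\frac{y^2}2\Big)=U''(y)\frac{y^2}2+O(\ell y^{-\beta}).$$
This gives $u_y=U'(\ell+y)-\frac12k_0yU'(y)+O(\ell y^{-\beta}+y^{1-\varepsilon})$. Therefore
$$u-V=U(\ell+y)-U(\ell)-U(y)+O(\ell y^{1-\beta}+y^{2-\varepsilon}).$$
Estimate (3.5) follows, because $U(\ell)=m$ and $0\le U(\ell+y)-U(y)\le C\ell y^{-\beta}$.

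Next,
$$U(\ell)+U(y)-U(\ell+y)\ge c\min(\ell,y)^{1-\beta},\qquad \ell y^{1-\beta}\le C\rho\min(\ell,y)^{1-\beta}.$$
This proves (3.6) in $\Sigma$, if $\rho_0$ is small. At a point outside $\Sigma$ with $y\le\rho_0/4$, the normal segment below it avoids $\{\rho<\rho_0/2\}$. There $u\le Cy$, which implies (3.6). For larger $y$, (3.6) is trivial. ∎

From now on,
$$y_R=R^{1+\mu/2}.$$
By (G3) and (3.5), if $m(P_0)\le R^2$, then
$$|u-V+m|\le CR^{2+\kappa}\quad\text{on }Q_R'\times\{y=y_R\}. \tag{3.7}$$
Under the same assumption, (G3) and Lemmas 2 and 4 show that
$$\nabla u\ \text{ and }\ \nabla V\ \text{ both equal }\ U'(y)\big(\nu+O(R^\mu)\big)\quad\text{in }Q_{2R}\cap\{y>R^{1+\mu}/2\}. \tag{3.8}$$

## 4. Two linear estimates

For a solution of $Lz=0$ vanishing on $\{y=0\}$, define its *trace*
$$Z=u_y^{1-p}z_y\big|_{y=0}.$$
The trace of $u_t$ is $-m_t$. Put $\psi=1-(\ell/\rho)^\beta\in[0,1]$. The next lemma is a boundary Harnack inequality which is uniform up to the blow-up time.

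**Lemma 5.** *Let $\ell(P_0)\le R$. Suppose that $Lz=0$ and $|z|\le1$ in $Q_R$, and that $z=0$ on $\{y=0\}$. Then in $Q_{R/8}$,*
$$|Z|\le C,\qquad|z-Z\psi|\le C\Big(\frac\rho R\Big)^{s/6},\qquad|Z(P)-Z(P')|\le C\Big(\frac dR\Big)^{s/6},$$
*where $d$ is the parabolic distance between $P$ and $P'$.*

*Proof.* By (S), $z=\mathcal O(1)$ in $Q_{3R/4}$. So $Z=\mathcal O(1)$ as well.

*Step 1: differences.* Let $\chi$ be a cutoff for $Q_{R/2}$, and put $w=\chi z$. Then $w=\mathcal O(1)$ and $f:=Lw=R^{-1}\mathcal O(\rho^{-1})$.

Let a star denote the translation $(\xi,t)\mapsto(\xi+\zeta,t-\theta)$, where $\theta\ge0$ and $d=(|\zeta|^2+\theta)^{1/2}\le R/8$. Put $\omega=d^2/(R\rho)$. In $G=Q_{3R/4}\cap\{\omega<1\}$ we have $d\le\rho^{1/2}$. By (G1), $\rho$ is comparable along the translation.

By Lemma 2, the coefficients of $b$ satisfy $|Db|\le C\rho^{-3/2}$ and $|b_t|\le C\rho^{-2}$. Also
$$|f^*-f|\le CR^{-1}\rho^{-1}\min(1,\,d/\rho+d^2/\rho^2).$$
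Hence, in $G$,
$$|L(w^*-w)|\le|f^*-f|+|(L-L^*)w^*|\le C\rho^{-2}\Big(\frac dR+\frac d{\rho^{1/2}}\Big)\le C\rho^{-2}\omega^s.$$
Here we used $\rho\le CR$ and $s<\frac12$. On the parabolic boundary of $G$, either $w^*-w=0$ or $\omega=1$. So (M) gives
$$|z^*-z|\le C\Big(\frac{d^2}{R\rho}\Big)^s\quad\text{in }Q_{R/8}. \tag{4.1}$$
Where $\omega\ge1$, this bound is trivial.

*Step 2: the normal ODE.* Use (4.1) for $d\le c\rho$, and interpolate with the bounds on third derivatives contained in $z=\mathcal O(1)$. This gives
$$\rho|Dz|+\rho^2|D^2z|+\rho^2|z_t|\le C(\rho/R)^{s/3}.$$
By Lemma 2, the normal component of $b$ is $(1+\beta)/\rho+O(1)$. By Lemma 4, $\rho_y=1+O(\rho)$. The equation $Lz=0$ therefore gives
$$(\rho^{1+\beta}z_y)_y=O\big(\rho^{\beta-1}(\rho/R)^{s/3}\big).$$
Integrating from $y=0$,
$$z_y=\beta Z\ell^\beta\rho^{-1-\beta}+O\big(\rho^{-1}(\rho/R)^{s/3}\big)=Z\psi_y+O\big(\rho^{-1}(\rho/R)^{s/3}\big).$$
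A second integration gives
$$|z-Z\psi|\le C(\rho/R)^{s/3}. \tag{4.2}$$

*Step 3: continuity of $Z$.* We may assume that $d/R$ is small. Put $y=\sqrt{dR}$.

If $\ell(P)>y$, then $Z=\mathcal O(1)$ gives $|Z(P)-Z(P')|\le Cd/\ell(P)\le C(d/R)^{1/2}$.

If $\ell(P)\le y$, then $\rho\asymp y$ and $\psi\ge c$ at both $(P,y)$ and $(P',y)$. By (3.3), the two values of $\psi$ differ by at most $C(d/y)^\beta$. Now (4.1) and (4.2) give the claim. ∎

Consider the Bessel heat operator
$$\mathcal B=\partial_t-\Delta_\xi-\partial_y^2-\frac{1+\beta}y\,\partial_y .$$
With respect to the measure $y'^{\,1+\beta}dx'$, its classical heat kernel is
$$\Gamma_t(x,x')=c\,t^{-\frac{n+1+\beta}2}\int_0^\pi\exp\Big(-\frac{|\xi-\xi'|^2+y^2+y'^2-2yy'\cos\theta}{4t}\Big)\sin^\beta\theta\,d\theta .$$
The numerator in the exponent is at least $|x-x'|^2$. So $\Gamma$ is smooth up to $y=0$, away from $\{x=x',\,t=0\}$.

We have $\mathcal B y^{-s}=s(\beta-s)y^{-s-2}>0$. The barrier $y^{-s}+|x|^2+Ct$ shows that bounded solutions in $\{y>0\}$ obey the maximum principle *without any boundary condition*. In particular, they are determined by their initial values.

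**Lemma 6.** *In $Q_R\cap\{y>R^{1+\mu}\}$, let $w$ be smooth and satisfy*
$$|w|+y|\nabla w|+y^2|\nabla^2w|\le N,\qquad|w_t-\Delta w-\tilde b\cdot\nabla w|\le NR^\mu y^{-2},$$
*where $|\tilde b-(1+\beta)\nu/y|\le CR^\mu/y$. Then there is a smooth $\bar w$ on $Q_{R/4}$ such that*
$$|\nabla^i\partial_t^j\bar w|\le C_{ij}NR^{-i-2j},\qquad\text{and}\qquad|w-\bar w|\le CNR^\kappa\ \text{ for }y\ge y_R .$$

*Proof.* In $Q_R$ the metric is Euclidean up to an error $O(R)$. Hence $|\mathcal Bw|\le CNR^\mu y^{-2}$. Put $\eta=R^\mu$, and rescale to $Q_1$ and $N=1$.

Let $\chi$ be a cutoff for $Q_1$. Let $\zeta(y)$ vanish for $y\le\frac32\eta$ and equal $1$ for $y\ge2\eta$. Then
$$\mathcal B(\chi\zeta w)=F_1+F_2,\qquad F_1=\chi\,\mathcal B(\zeta w).$$
Here $|F_1|\le C\eta^sy^{-2-s}$. The term $F_2$ is supported in $Q_1$, vanishes on $Q_{1/2}$, and satisfies $|F_2|\le C/y$.

By Duhamel's formula, $\chi\zeta w=\Gamma*F_1+\Gamma*F_2$. The maximum principle gives $|\Gamma*F_1|\le C\eta^sy^{-s}$, which is at most $CR^{s\mu/2}$ when $y\ge\eta^{1/2}$. All derivatives of $\bar w=\Gamma*F_2$ are bounded on $Q_{1/4}$, because the kernel is smooth off the diagonal. ∎

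## 5. Proof of Theorem A

Near points where $m$ is bounded below by a fixed constant, and for $\tau\le t\le3t_1$, the result follows from Schauder estimates (§2). Elsewhere, Lemma 5 with $z=u_t$ and $R=R_0$ shows that $m_t$ is bounded and Hölder continuous.

We turn to spatial regularity. Fix $P_0$ with $m(P_0)$ small. For small $r$, define $R$ by $r=R^{1+\kappa/3}$. We claim that some polynomial $\Pi$ of degree at most two satisfies
$$\sup_{|\xi|<r}|m(\cdot,t_0)-\Pi|\le Cr^2R^{\kappa/3-\varepsilon}\le Cr^{2+\kappa/4}. \tag{5.1}$$

*Case $m(P_0)>R^2$.* By (3.3), $m\asymp m(P_0)$ for $|\xi|<r$. Lemma 3 bounds the Taylor remainder by $Cr^3R^{-1-\varepsilon}$. This is (5.1).

*Case $m(P_0)\le R^2$.* Put $w=u-V-h(\xi_0)(t-t_0)$. By (G3) and (3.5), $|w|\le CR^{2-\varepsilon}$ in $Q_{2R}\cap\{y>R^{1+\mu}/2\}$. In that region,
$$w_t-\Delta w-\tilde b\cdot\nabla w=f:=\Delta V+|\nabla V|^p+h-h(\xi_0),$$
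where $\tilde b$ is the average of $p|v|^{p-2}v$ over the segment of vectors $v$ from $\nabla V$ to $\nabla u$.

By (3.8), $\tilde b$ satisfies the hypothesis of Lemma 6. By (3.4), $|f|+y|\nabla f|\le CR^{2\mu}$. Interior Schauder estimates at scale $y$ show that Lemma 6 applies with $N=CR^{2-\varepsilon}$. Together with (3.7), it gives
$$|m(\xi,t_0)+\bar w(\xi,y_R,t_0)|\le CR^{2+\kappa-\varepsilon}\qquad\text{for }|\xi|<R/4 .$$
Replacing $\bar w$ by its Taylor polynomial in $\xi$ costs $CR^{2-\varepsilon}(r/R)^3=CR^{2+\kappa-\varepsilon}$. This proves (5.1).

In both cases the Taylor expansion can be made in any fixed smooth chart. Campanato's characterization of Hölder spaces therefore bounds $m(\cdot,t)$ in $C^{2+\kappa/4}(\partial\Omega)$, uniformly in $t$. Since $m$ is Lipschitz in $t$, interpolation shows that $Dm$ and $D^2m$ are Hölder continuous in $t$. ∎

## 6. Proof of Theorem B

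From now on $T<\infty$. By interior estimates, $u$ and bounded solutions of $Lz=0$ extend to $t=T$ inside $\Omega$. By Lemma 5, traces extend to $t=T$ near $S$. Letting $t_0\uparrow T$, the estimates of §§3–4 hold on boxes centred at $(a,T)$, $a\in S$.

**Parts (i) and (ii).** The gradient is bounded outside $\Sigma$. Inside $\Sigma$, as $\rho\to0$, we have $\rho\sim\ell+y$ and $\nabla u=U'(\rho)(\nu+o(1))$. This gives $S=\{m(\cdot,T)=0\}$, the formula for $\nabla u$, and
$$\|\nabla u(t)\|_\infty^{2-p}\sim(p-2)\min_{\partial\Omega}m(\cdot,t). \tag{6.1}$$
Since $m\ge0$, we have $Dm(a,T)=0$, $q_a\ge0$ and $\lambda(a)\ge0$. The expansion of $m$ is Taylor's formula.

Minimum points $\xi(t)$ of $m(\cdot,t)$ accumulate only on $S$. Hence
$$m(\xi(t),t)\ge-\int_t^Tm_t(\xi(t),t')\,dt'\ge(\lambda_*-o(1))(T-t).$$
Evaluating $m$ at a point where $\lambda=\lambda_*$ gives the opposite inequality. This proves the formula for the rate. The formula for $\lambda(a)$ follows from Lemma 5 with $z=u_t$, since $\psi=1$ on the normal at $(a,T)$.

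For (iii) and (iv) we need a Hopf lemma at the singular point.

**Lemma 7.** *Let $z$ be a bounded solution of $Lz=0$ near $(a,T)$, $a\in S$, vanishing on $\{y=0\}$. If $z>0$ for $y>0$ and $t\le T$, then $Z(a,T)>0$.*

*Proof.* Put $d=(|\xi|^2+y^2+T-t)^{1/2}$, and define
$$G=\{d<d_0,\ y>d^{3/2},\ t<T\},\qquad W_1=\Big(\frac{d^{3/2}}y\Big)^s,\qquad W=W_1+A\big(d_0^{s/2}-y^{s/2}\big).$$
In $G$ we have $\ell\le Cd^2$. So $b=(1+\beta)(\nu+o(1))/y$ as $d_0\to0$. Consequently
$$L(-y^{s/2})\ge cy^{s/2-2},\qquad LW_1-3W_1d^{-2}\ge W_1\big(cy^{-2}-Cy^{-1}d^{-1}\big).$$
The last expression is nonnegative unless $y\ge c'd$, and in that case it is at least $-Cy^{s/2-2}$. So for a large $A$, independent of small $d_0$,
$$LW\ge3W_1d^{-2}+y^{s/2-2}\quad\text{in }G. \tag{6.2}$$
Fix a small $d_0$ with $Ad_0^{s/2}\le\frac12$.

We have $W\ge1$ on $\{y=d^{3/2}\}$, and $z\ge c_0>0$ on $\overline G\cap\{d=d_0\}$. The maximum principle gives $z\ge c_0(1-W)$ in $G$. Set $\xi=0$, let $t\to T$, and then let $y\to0$. By Lemma 5, $Z(a,T)\ge c_0/2$. ∎

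**Part (iii).** Suppose $u_t\ge0$ in a box at $(a,T)$. If $u_t$ had interior zeros at time $T$, or at times tending to $T$, the strong maximum principle would make $u$ stationary in that box. This is impossible since $a\in S$. So Lemma 7 applies to $z=u_t$.

**Part (iv).** The function $z=-u_{\xi_1}$ solves $Lz=0$, is nonnegative for $\xi_1>0$, and vanishes for $\xi_1=0$. By the strong maximum principle it is positive for $\xi_1,y>0$ near $(a,T)$, since otherwise $a$ would not be isolated in $S$.

Take $G$ and $W$ as above. The classical Hopf lemma gives $z\ge c_0\xi_1$ on $\overline G\cap\{d=d_0,\ \xi_1\ge0\}$. By Lemma 2, $|u_{\xi_1}|\le C\xi_1y^{-\varepsilon}$, so $|b_1|\le C\xi_1/y$. For small $d_0$, (6.2) gives
$$L\big(\xi_1(1-W)\big)=-\xi_1LW+2W_{\xi_1}-b_1(1-W)\le\xi_1\Big(-LW+\frac{3W_1}{d^2}+\frac Cy\Big)\le0 .$$
Thus $z\ge c_0\xi_1(1-W)$ in $G\cap\{\xi_1>0\}$.

Integrate this from $\xi=0$ to $\xi=Re_1$, at $y=y_R$ and $t=T$. For small $R$ we get $u(0,y_R,T)-u(Re_1,y_R,T)\ge cR^2$. By (3.7), $m(Re_1,T)\ge cR^2-o(R^2)$. Hence $q_a(e_1)>0$.

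**Part (v).** Put $w=\bar u(\cdot,t+\sigma)-u-\sigma u_t$. By convexity, $Lw\ge0$ in $\Omega\times(T/2,T)$. Also $w\ge0$ on $\partial\Omega$, and $w\ge-o(\sigma)$ at $t=T/2$. So $w\ge-o(\sigma)$ throughout. Let $t\to T$, then let $x\to a$ along the normal, and use (ii). ∎

## 7. Proof of Theorem C

### 7.1. Openness

Suppose $T<\infty$, $\lambda_*>0$ and $u_0^j\to u_0$ in $\mathcal X$. Then $\liminf T_j\ge T$. By continuous dependence and the uniform bounds of Theorem A, $m^j\to m$ in $C^{2,1}$ on compact subintervals of $(0,T)$.

Fix $a\in S$. The uniform Hölder bound provides $\theta>0$ such that, for large $j$,
$$m^j_t(a,t)\le-\lambda(a)/2\qquad\text{whenever }|t-T|\le\theta,\ t<T_j .$$
Since $m^j>0$, every $t'\in(T-\theta,T)$ satisfies
$$\limsup_j\,\min(T_j,T+\theta)\le t'+\frac{2m(a,t')}{\lambda(a)}.$$
Letting $t'\to T$, we find $T_j\to T$.

Theorem A now gives $m^j(\cdot,T_j)\to m(\cdot,T)$ in $C^2$, and $m^j_t(\cdot,T_j)\to m_t(\cdot,T)$ uniformly. So the set $\{T<\infty,\ \lambda_*>0\}$ is open. A unique nondegenerate minimum point is stable under $C^2$ perturbations. Hence $\mathcal G$ is open, and $T,a,\lambda(a),q_a$ are continuous on it.

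### 7.2. Perturbing the data

For $\varphi\in\mathcal X$, let $z_\varphi$ solve $Lz=0$ with zero boundary values and $z(0)=\varphi$. Let $Z_\varphi$ be its trace. By convexity and the maximum principle, the solution with data $u_0+\varphi$ lies above $u+z_\varphi$, as long as both exist.

Apply (3.6) to that solution and (3.7) to $u$. For $a\in S$ and $\|\varphi\|_{C^1}\le1$ we obtain
$$z_\varphi(\xi,y_R,t)\le m(\xi,t)+CR^{2+\kappa}\qquad\text{if }(\xi,t)\in Q_R'(a,T)\text{ and }t<T(u_0+\varphi). \tag{7.1}$$

**Claim.** *Let $0\le\varphi\not\equiv0$. Suppose there is $A>0$ with $T(u_0+\sigma\varphi)>T-A\sigma$ for all small $\sigma>0$. Then $\lambda_*>0$.*

To see this, use (7.1) for $\sigma\varphi$, with $\xi=0$, $t=T-A\sigma$ and $R=2\sqrt{A\sigma}$. Divide by $\sigma$ and let $\sigma\to0$. Lemma 5 gives $Z_\varphi(a,T)\le A\lambda(a)$. The left side is positive by Lemma 7, which proves the Claim.

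By comparison and (6.1), $\sigma\mapsto T(u_0+\sigma\varphi)$ is nonincreasing. It is thus differentiable almost everywhere on the set where it is finite. The Claim applies at every point of differentiability, and this proves Theorem C(ii).

### 7.3. Differentiability of a vanishing trace

**Lemma 8.** *Let $a\in S$ and $R_1\le R_0$. Suppose that $Lz=0$ and $|z|\le1$ in $Q_{R_1}(a,T)$, that $z=0$ on $\{y=0\}$, and that $Z(a,T)=0$. Then $DZ(a,T)$ exists, $|DZ(a,T)|\le C/R_1$, and*
$$|Z-DZ(a,T)\cdot\xi|\le C(r/R_1)^{1+\kappa/4}\quad\text{on }Q_r',\quad r\le R_1/8. \tag{7.2}$$
*Moreover, $z(\xi,y_R,t)=DZ(a,T)\cdot\xi+o(R)$ on $Q'_{R/8}$ as $R\to0$.*

*Proof.* Let $N(R)=\sup_{Q_R}|z|$ for $R\le R_1$. By (S) and (3.8), Lemma 6 applies to $z$ on $Q_{R/2}$ and provides a smooth function $\bar z$. Together with Lemma 5, this gives in $Q_{R/8}$
$$|z-\bar z|\le CN(R)R^\kappa\ \ \text{for }y\ge y_R,\qquad|z-Z\psi|\le CN(R)R^\kappa\ \ \text{for }y\le y_R .$$
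At $y=y_R$ we have $\psi=1+O(R^\kappa)$. So $Z$, $z|_{y=y_R}$ and $\bar z|_{y=0}$ differ by at most $CN(R)R^\kappa$.

Let $g_R$ be the value of $D\bar z$ at $(a,T)$, so that $|g_R|\le CN(R)/R$. Expand $\bar z$ and use $Z(a,T)=0$. For $r\le R/8$ we obtain
$$N(r)\le CN(R)\Big[\frac rR+R^\kappa\Big],\qquad\sup_{Q_r'}|Z-g_R\cdot\xi|\le CN(R)\Big[\frac{r^2}{R^2}+R^\kappa\Big].$$

Write $\hat r=r/R_1$ and $\hat R=R/R_1\ge R$. Iterating the first inequality with a small fixed ratio $r/R$ gives $N(r)\le C\hat r^{1-\varepsilon}$. In the second, choose $\hat r=\hat R^{1+\kappa/2}$. Its right side is then at most $C\hat R^{1+\kappa-\varepsilon}\le C\hat r^{1+\kappa/4}$.

Comparing consecutive dyadic values of $r$, we see that the corresponding slopes converge geometrically. This gives (7.2) and the bound on $DZ(a,T)$. The last assertion holds because $N(R)R^\kappa=o(R)$. ∎

### 7.4. Density

Let $\mathcal H=H^k(\Omega)\cap H_0^1(\Omega)$ with $k>n/2+2$. This Hilbert space embeds compactly and densely in $\mathcal X$, and its elements belong to $C^2(\overline\Omega)$.

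Any blowing-up datum can be approximated in $\mathcal X$ *from above* by elements of $\mathcal H$: approximate it, then add a small multiple of the first Dirichlet eigenfunction. These larger data also blow up. So it suffices to approximate a given $v_0\in\mathcal H$ with $T(v_0)<\infty$.

*Step 1: a minimization.* For large $\Lambda$, minimize
$$T(u_0)+\Lambda\|u_0-v_0\|_{\mathcal H}^2\qquad\text{over }u_0\in\mathcal H .$$
A minimizer $u_0$ exists, by the compact embedding and the lower semicontinuity of $T$. It blows up, and $g=u_0-v_0$ satisfies $\|g\|_{\mathcal H}^2\le T(v_0)/\Lambda$. We show that $u_0\in\mathcal G$.

By minimality,
$$T(u_0+\varphi)\ge T-2\Lambda\langle g,\varphi\rangle_{\mathcal H}-\Lambda\|\varphi\|_{\mathcal H}^2\qquad\text{for all }\varphi\in\mathcal H. \tag{7.3}$$
The Claim in §7.2 gives $\lambda_*>0$.

*Step 2: constraints on traces.* Let $a\in S$, $\varphi\perp g$, $A>\Lambda\|\varphi\|_{\mathcal H}^2$ and $e\in\mathbb R^{n-1}$. By (7.3), we may apply (7.1) to $\sigma\varphi$ at $t=T-A\sigma^2$ and $\xi=\sigma e$. Take $R$ to be a large fixed multiple of $|\sigma|$. For small $\sigma$ of either sign,
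$$\sigma z_\varphi(\sigma e,y_R,t)\le\sigma^2\big(A\lambda(a)+q_a(e)\big)+o(\sigma^2).$$
Dividing by $|\sigma|$ and using both signs gives $Z_\varphi(a,T)=0$. Dividing by $\sigma^2$ and using Lemma 8 then gives
$$DZ_\varphi(a,T)\cdot e\le A\lambda(a)+q_a(e)\qquad\text{for all }e .$$
Thus $DZ_\varphi(a,T)\perp\ker q_a$.

By Lemma 7, the linear functional $\varphi\mapsto Z_\varphi(a,T)$ is nonzero. Its kernel is therefore exactly $g^\perp$, for every $a\in S$. We conclude that every $z=z_\varphi$ with $\varphi\in\mathcal H$ has two properties:

**(P1)** For $a,a'\in S$, $Z(a',T)=c_{a,a'}Z(a,T)$, with $c_{a,a'}\neq0$ independent of $z$.

**(P2)** If $Z(a,T)=0$, then $DZ(a,T)\perp\ker q_a$.

*Step 3: solutions starting at later times.* For $0<t'<T$, the set $\{z_\varphi(t'):\varphi\in\mathcal H\}$ is dense in $L^2(\Omega)$.

Indeed, let $\zeta(t')$ be orthogonal to it. Solve the adjoint Dirichlet problem $\zeta_t+\Delta\zeta=\operatorname{div}(b\zeta)$ on $(0,t')$. By duality, $\zeta(0)=0$. Since $u_0\in C^2(\overline\Omega)$, we have $u\in W_r^{2,1}(\Omega\times(0,t'))$ for all $r<\infty$. Hence
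$$\|\zeta_t+\Delta\zeta\|_{L^2}\le M(t)\|\zeta\|_{H^1}\qquad\text{with }M\in L^2(0,t').$$
The backward uniqueness theorem [BT, G] states that a strong solution of this inequality, with zero boundary values and $\zeta(0)=0$, vanishes identically. So $\zeta(t')=0$, which proves the density.

Now let $z$ be any bounded solution of $Lz=0$ in $\Omega\times(t',T)$ with zero boundary values. By density, parabolic smoothing and the maximum principle, $z$ is a uniform limit of functions $z_{\varphi_j}$ for $t$ near $T$. By Lemma 5, $z$ satisfies (P1).

If $Z(a,T)=0$, we can arrange $Z_{\varphi_j}(a,T)=0$ by subtracting from $\varphi_j$ vanishing multiples of a fixed positive element of $\mathcal H$. The bound on $DZ(a,T)$ in Lemma 8 then shows that $z$ satisfies (P2).

*Step 4: test solutions.* Fix $a\in S$ and $\chi\in C_c^\infty(\mathbb R^n_+)$. Let $z^R$ solve $Lz=0$, with zero boundary values and
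$$z^R(\cdot,T-R^2)=\chi(\xi/R,\,y/R)$$
in the coordinates at $a$.

The functions $z^R(R\xi,Ry,T+R^2t)$ are uniformly bounded. By (3.8), the coefficients of their equations converge to those of $\mathcal B$, locally uniformly in $\{y>0\}$. Bounded solutions of $\mathcal B\bar z=0$ are determined by their initial values. So these functions converge locally uniformly in $\{y>0\}$ to $\Gamma_{t+1}\chi$. Lemma 5 transfers the convergence to the traces:
$$Z^R(R\xi,T)\longrightarrow F_\chi(\xi):=(\Gamma_1\chi)(\xi,0)\qquad\text{for }|\xi|<\tfrac18 .$$
At any other point $a'\in S$, the same argument with limiting initial value zero gives $Z^R(a',T)\to0$.

Choose $\chi_0\ge0$, nontrivial and radial in $\xi$. Then $F_{\chi_0}(0)>0$. A second point $a'\in S$ would contradict (P1). Hence $S=\{a\}$.

Finally, suppose that $\ker q_a$ contains a unit vector $e$. Take $\chi_1=(\xi\cdot e)\chi_0$. The formula for $\Gamma$ gives
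$$F_{\chi_1}(0)=0,\qquad\partial_eF_{\chi_1}(0)=\frac12\int(\xi'\cdot e)^2\,\Gamma_1(0,x')\,\chi_0(x')\,y'^{\,1+\beta}dx'>0 .$$
Let $z_0^R,z_1^R$ be the solutions corresponding to $\chi_0,\chi_1$. Put $z=z_1^R-c_Rz_0^R$, with $c_R$ chosen so that $Z(a,T)=0$. Then $c_R\to0$.

By (P2) and (7.2) with $R_1=R$, we have $|Z(R\theta e,T)|\le C|\theta|^{1+\kappa/4}$ for small $\theta$, uniformly in $R$. Letting $R\to0$ gives $|F_{\chi_1}(\theta e)|\le C|\theta|^{1+\kappa/4}$. This contradicts $\partial_eF_{\chi_1}(0)>0$.

So $q_a$ is positive definite and $u_0\in\mathcal G$. Letting $\Lambda\to\infty$ completes the proof of Theorem C. ∎
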